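\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathcal H}
\newcommand{\Bl}{\mathcal B}
\newcommand{\Dm}{\mathcal D}
\newcommand{\Nn}{\mathcal N}
\newcommand{\En}{\mathcal E}
\newcommand{\Lo}{\mathcal L}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Uu}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}

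\title{Smooth finite time collisions of Yang--Mills instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the energy critical $SU(2)$ Yang--Mills equation in $\R^{4+1}$. We construct smooth finite energy solutions in which any number of instantons, with arbitrary distinct velocities, collapse at a single spacetime point. By colliding an instanton with an anti-instanton, we also obtain, for every $\alpha>1/2$, a \emph{smooth} solution concentrating at the scale $t|\log t|^{-\alpha+o(1)}$. The exponent is $\alpha=2/(\gamma-1)^2$, where $\gamma$ is the relative Lorentz factor of the two bubbles.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns finite time singularities of the energy critical Yang--Mills equation
\begin{equation}\label{eq:YM}
\nabla^\mu F_{\mu\nu}=0,\qquad F=dA+A\wedge A,
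\end{equation}
on $\R^{4+1}$ with gauge group $SU(2)$. We identify $\R^4$ with the quaternions $\mathbb H$ and the Lie algebra with $\g=\im\mathbb H$. The basic static solution is the instanton \cite{BPST75}. In the singular gauge it reads
\begin{equation}\label{eq:instanton}
I_\eps=\frac{\eps^2}{\eps^2+|x|^2}\,\theta,\qquad \theta=\frac{\im(x\,d\bar x)}{|x|^2}.
\end{equation}
Replacing $x$ by $\bar x$ gives the anti-instanton. For $|v|<1$, let $F^{v,\sigma}$ be the curvature of the unit scale instanton ($\sigma=+$) or anti-instanton ($\sigma=-$), boosted to velocity $v$. We compare fields through the gauge invariant tensor $Q[F]_{\alpha\beta\mu\nu}=\ip{F_{\alpha\beta}}{F_{\mu\nu}}$, which determines the energy, momentum and topological densities. The singularity is placed at the origin and approached as $t\downarrow0$.

\begin{definition}
A \emph{collision of type} $(v_j,\sigma_j)_{j=1}^N$ is a smooth finite energy solution of \eqref{eq:YM} on $(0,t_0]\times\R^4$ for which there are $\lambda_j(t)=o(t)$ and $x_j(t)=v_jt+o(t)$ such that
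\begin{equation}\label{eq:collision}
\lim_{t\to0}\int_{|x|\le t}\Big|Q[F](t,x)-\sum_{j=1}^N\lambda_j^{-4}\,Q[F^{v_j,\sigma_j}]\Big(0,\frac{x-x_j}{\lambda_j}\Big)\Big|\,dx=0.
\end{equation}
\end{definition}

In rough form, our result is as follows.

\begin{theorem}\label{thm:rough}
For any distinct velocities $v_1,\dots,v_N$ there is a collision of type $(v_j,+)_{j=1}^N$. For every $\alpha>1/2$ there is a collision of an instanton and an anti-instanton whose smaller scale is $t|\log t|^{-\alpha+o(1)}$.
\end{theorem}

\emph{Overview of the introduction:} Section~\ref{in:previous} reviews earlier work, and Section~\ref{in:geometry} describes the geometric picture. The precise statements are in Section~\ref{in:main}, and the proof is outlined in Section~\ref{in:ideas}.

\subsection{Singularity formation: rough versus smooth data}\label{in:previous}

Oh and Tataru \cite{OT21} proved that a finite energy solution of \eqref{eq:YM} can only become singular by bubbling off a boosted static solution. Soliton resolution predicts a finite superposition of such bubbles, each with its own velocity and scale. In the equivariant class, where all velocities vanish, this is a theorem of Jendrej and Lawrie \cite{JL25}. We address the converse question of which superpositions occur.

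The singular solutions known to us are equivariant, up to the symmetries of the equation, and come from two constructions.
\begin{itemize}
\item Krieger, Schlag and Tataru \cite{KST09} obtained one bubble with $\lambda=t|\log t|^{-\alpha}$ for each $\alpha>3/2$. Their solutions are barely more regular than $H^1$ at the light cone.
\item Rapha\"el and Rodnianski \cite{RR12} obtained one bubble from smooth data, with $\lambda\sim ct|\log t|^{-1/2}$. This law, with $c=\sqrt{2/3}$, had been derived formally by Bizo\'n, Ovchinnikov and Sigal \cite{BOS04}.
\end{itemize}
Two questions were left open. Can bubbles with different velocities meet at one singular point? Can smooth data produce a logarithmic exponent other than $1/2$? Theorem~\ref{thm:rough} answers both in the affirmative.

\paragraph{Many body problems.}
Jendrej \cite{Jen19} constructed an equivariant two-bubble Yang--Mills field in infinite time. Concentric finite time bubble trees are known for $2$-equivariant wave maps \cite{JK25,KP26}.

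The closest results concern the focusing energy critical wave equation. In dimension three, Kadar \cite{Kad26} constructed collisions of arbitrarily many solitons with finite regularity, and smooth collisions of two or three. He showed that the tails of boosted solitons enter the scale equations at leading order, and that tuning the velocities then yields a continuum of smooth rates. Our exponent $\alpha$ has the same origin. In dimension four, Collot and Li \cite{CL26} constructed a smooth symmetric collision of two solitons, at a nearly self-similar rate depending on the velocity. Our collisions are also nearly self-similar, but they allow any number of bubbles and require no symmetry.

\subsection{Geometric setup}\label{in:geometry}

Inside the light cone put $\tau=\sqrt{t^2-|x|^2}$ and $s=-\log\tau$. The Minkowski metric is $\tau^2(-ds^2+h)$, where $(\Hy,h)$ is hyperbolic $4$-space. The singularity is at $s=\infty$, and the line $x=v_jt$ becomes a point $y_j^*\in\Hy$.

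Self-duality is conformally invariant. An instanton of size $\eps=\lambda/\tau$ in a conformal chart of $\Hy$ is therefore an exact $s$-independent solution inside the cone. Its tail is not smooth across the cone. Making it smooth adds a field of the opposite duality and of size $\eps^2$. This field and the tails of the other bubbles act on the scales through an averaged system
\begin{equation}\label{eq:ODE}
\frac{d}{ds}\log\eps_j\approx-\sum_kM_{jk}\,\eps_k^2,\qquad M_{jj}=\frac34 .
\end{equation}
For one bubble, \eqref{eq:ODE} gives $\eps^2\sim2/(3s)$, which is the law of \cite{BOS04}.

\subsection{Main result}\label{in:main}

Write $\gamma_j=(1-|v_j|^2)^{-1/2}$ and $\gamma_{jk}=\gamma_j\gamma_k(1-v_j\cdot v_k)$.

\begin{theorem}[Many bubbles]\label{thm:many}
Let $v_1,\dots,v_N$ be distinct and let $\sigma_j\in\{\pm\}$. Assume that either
\begin{enumerate}
\item[(a)] all signs are equal, or
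\item[(b)] $\sum_{k\ne j}(\gamma_{jk}-1)^{-2}<1/4$ for every $j$.
\end{enumerate}
Then there is a collision of type $(v_j,\sigma_j)_{j=1}^N$. For some $C$ and all small $t$,
\[
C^{-1}\frac{t^2}{|\log t|}\le\sum_j\lambda_j(t)^2\le C\frac{t^2}{|\log t|},\qquad \min_j\lambda_j(t)\ge t|\log t|^{-C}.
\]
\end{theorem}

\begin{theorem}[A continuum of smooth rates]\label{thm:rates}
Let $\alpha>1/2$. Let $v_1=0$, and let $v_2$ be real with $\gamma_2=1+\sqrt{2/\alpha}$. There is a collision of type $((v_1,+),(v_2,-))$ with
\[
\lambda_1(t)=\Big(\sqrt{\tfrac23}+o(1)\Big)\frac{t}{|\log t|^{1/2}},\qquad \lambda_2(t)=\frac{t}{|\log t|^{\alpha+o(1)}}.
\]
\end{theorem}

\begin{remark}[Convergence of the connection]
The proof gives more than \eqref{eq:collision}. On the hyperboloids $\{s=\mathrm{const}\}$, in a fixed neighbourhood of $y_j^*$, the connection is gauge equivalent to an instanton up to an error tending to zero in $\dot H^1$. See Lemma~\ref{lem:structure}.
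\end{remark}

\begin{remark}[Other groups]
Both theorems hold for every compact nonabelian gauge group, since its Lie algebra contains $\mathfrak{su}(2)$. For groups of large rank one can also superpose one-bubble solutions in commuting subgroups, where they do not interact. This is impossible for $SU(2)$.
\end{remark}

\begin{remark}[Scope]
We do not study stability or classification. In Theorem~\ref{thm:many} we do not determine the individual scales, because the matrix $M$ depends on the relative gauge orientations, which we do not track.
\end{remark}

\subsection{Ideas of the proof}\label{in:ideas}

We evolve smooth data towards the singularity. The argument has three parts.

\emph{A variable without zero modes.}
Near an instanton, the anti-self-dual part $\beta$ of the curvature on $\Hy$ solves a covariant wave equation with no potential term from the instanton. This is a gauge covariant form of the Bogomolny factorisation used in \cite{RS10,RR12}. The bubbles are almost static in the variable $s$, so the sources in this equation are quadratically small. We therefore need no refined approximate solution.

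\emph{Identification of the radiation.}
We divide the curvature by its expected size $1/s$ and pass to a limit. The weak limit is an explicit sum of Maxwell fields. The difficulty is strong convergence, since high frequency waves could bounce between the approaching bubbles and gain energy. We show that the defect measure lives on rays emitted by the bubbles. Each bubble is then illuminated from finitely many directions, and such a wave exchanges no momentum with it. For this last step we separate low and high spherical harmonics around each bubble, a decomposition that Collot and Li \cite{CL26} use to decouple their two solitons. A virial identity on $\Hy$ then shows that the measure vanishes.

\emph{Modulation.}
Each bubble has eight momenta, which are unstable as $s\to\infty$. We select them, together with the positions, by a topological argument as in \cite{CMM11}. The scales obey \eqref{eq:ODE}. For equal signs, the quadratic form of $M$ is a squared Bergman norm, and this forces collapse.

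\paragraph{Overview:}
Section~\ref{sec:setup} fixes notation and Section~\ref{sec:pre} collects preliminaries. Section~\ref{sec:slice} contains the estimates on a single slice, Section~\ref{sec:mod} the modulation equations, and Section~\ref{sec:lin} the energy and Morawetz estimates. We identify the radiation in Section~\ref{sec:rad} and prove the theorems in Section~\ref{sec:nonlin}. Explicit computations are in Appendix~\ref{app}.

\section{Geometric and analytic setup}\label{sec:setup}

We write $\nabla$ for the covariant derivative, including the Levi-Civita connection, and $D$ for the covariant exterior derivative. A subscript indicates the connection when needed, and $0$ denotes the trivial one. Norms without a subscript are spatial $L^2$ norms, and $(\cdot,\cdot)$ is the spatial $L^2$ pairing. By Kato's inequality $|d|u||\le|\nabla u|$, the Hardy and Sobolev inequalities hold uniformly in the connection. Constants may depend on the fixed data $(v_j,\sigma_j)$.

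\subsection{Foliation and equations}

Let $R_0$ be large. Define $H$ by $H(0)=1$ and $H'(\varrho)=\chi(\varrho)\varrho/\sqrt{1+\varrho^2}$. Here $\chi$ is smooth and nonincreasing, equals $1$ for $\varrho\le R_0$, and vanishes for $\varrho\ge\sqrt{1+R_0^2}$. Then $|H'|<1$ and $H-\varrho H'>0$. Hence
\[
\Sigma_s=e^{-s}\{t=H(|x|)\}
\]
is a spacelike foliation of $\{t>0\}$. The slices are flat outside the light cone. They are the hyperboloids $\tau=e^{-s}$ over a large ball of $\Hy$, which we call the \emph{inner region}. We take $R_0$ so large that the concentric ball with radius smaller by $2$ contains all $y_j^*$. We work in $\Dm=\{|x|\le5t\}$. \emph{Future} means increasing $s$, and $\partial_s$ is the covariant derivative along $-x^\mu\partial_\mu$.

In the inner region let $E=\iota_{\partial_s}F$, and let $B=B^++B^-$ be the restriction of $F$ to the slices. Equation \eqref{eq:YM} and the Bianchi identity become
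\begin{equation}\label{eq:system}
\partial_sE-E=-D^*B=-2D^*B^\pm,\qquad D^*E=0,\qquad \partial_sB=DE
\end{equation}
on $\Hy$. Differentiate the last equation and use the Weitzenb\"ock formula on $\Lambda^\pm$, in which only $B^\pm$ appears. The result is
\begin{equation}\label{eq:wave}
\Lo_AB^\pm=O(|E|^2+|B^\pm|^2),\qquad \Lo_A:=\partial_s^2-\partial_s+\nabla^*\nabla-4 .
\end{equation}

\subsection{Instantons and their tails}

For $y\in\Hy$, boost $y$ to rest and put $z=2x/(t+\tau)$ and $r=|z|$. Then
\[
h=w^2|dz|^2,\qquad w=(1-r^2/4)^{-1}.
\]
Near the $j$th bubble we use these coordinates centred at its position $y_j$, with $z$ replaced by $\bar z$ if $\sigma_j=-$. We orient the chart so that
\[
\omega=dz\wedge d\bar z=d(r^2\theta)
\]
is anti-self-dual. Each bubble is then modelled on the self-dual connection $I=I_{\eps_j}(z)$, with curvature $B_I$. Near a bubble we write $\beta=B^-$ and often drop the index $j$. We put
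\[
f_\eps=\frac{r^2}{\eps^2+r^2},\qquad \Omega_R=\{R/2<r<R\},\qquad \norm{u}_{\dot H^1(\Omega_R)}=\norm{\nabla u}_{L^2(\Omega_R)}+\norm{u/r}_{L^2(\Omega_R)} .
\]
Sums over $R$ are dyadic.

In the chart centred at $y_k^*$, define the Maxwell field
\begin{equation}\label{eq:tail}
\Phi_k=d(r^{-2}\theta)+\frac{\omega}{16}.
\end{equation}
In the rest frame of $y_k^*$ we have $r^{-2}+r^2/16=t^2/|x|^2-1/2$. Thus $\Phi_k$ extends smoothly across the light cone, and is singular only on the \emph{worldline} $x=v_kt$. For $O=(O_1,\dots,O_N)\in SO(\g)^N$ put
\begin{equation}\label{eq:M}
M_{jk}(O)=\tfrac12\ip{O_k\Phi_k^-(y_j^*)}{O_j\omega},
\end{equation}
where $\omega$ and the anti-self-dual part refer to the chart centred at $y_j^*$.

\begin{lemma}[Interaction matrix]\label{lem:M}
We have $M_{jj}=3/4$. Under the hypotheses of Theorem~\ref{thm:many} there is $c_*>0$ such that
\begin{equation}\label{eq:positive}
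\sum_{j,k}M_{jk}(O)c_jc_k\ge c_*\Big(\sum_jc_j\Big)^2\qquad\text{for all }c_j\ge0\text{ and all }O.
\end{equation}
In the setting of Theorem~\ref{thm:rates}, if $O_1=O_2$ then $M_{12}=M_{21}=3/(\gamma_2-1)^2=3\alpha/2$.
\end{lemma}

The proof is in Appendix~\ref{app}.

\subsection{Controlled solutions}

Let $\Bl_j(\varrho)$ be the ball of radius $\varrho$ about $y_j^*$ in $\Hy$. Fix small constants $\delta$ and $\eta_0$, with the balls $\Bl_j(10\delta)$ disjoint. Let $\chi_j$ be a cutoff equal to $1$ on $\Bl_j(2\delta)$ and supported in $\Bl_j(3\delta)$. We measure the radiation by
\begin{multline}\label{eq:N}
\Nn(s)^2=\int_{(\Sigma_s\cap\Dm)\setminus\bigcup_j\Bl_j(\delta)}\big(|F|^2+t^2|\nabla_{t,x}F|^2\big)\,dx\\
+\sum_j\int_{\Bl_j(2\delta)}\big(|\beta|^2+|\nabla\beta|^2+|\partial_s\beta|^2\big).
\end{multline}
The first integral uses Cartesian components and the second uses $h$. Both are scale invariant.

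\emph{Scales and positions.}
Fix a radial cutoff $0\le\zeta\le1$ on $\R^4$, equal to $1$ on $\{r\le1\}$ and supported in $\{r<2\}$. Let $\varphi\in C_c^\infty$ satisfy $\nabla\varphi=-\zeta z$. Let $q=\ip{B}{*B}\,d\mathrm{vol}_h$, and let $q_1$ be the same density for $I_1$. We call $(\eps,y)$ \emph{parameters} of the $j$th bubble if
\begin{gather}
\int\varphi(z/\eps)\,q=\int\varphi\,q_1,\qquad \int(\nabla\varphi)(z/\eps)\,q=0,\label{eq:moments}\\
\int_{\Bl_j(4\delta)}\big||B|^2-|B_I|^2\big|\le\eta_0 .\label{eq:close}
\end{gather}
Both $\varphi$ and $q_1$ are radially decreasing, so the Jacobian of \eqref{eq:moments} in $(\log\eps,y/\eps)$ is nondegenerate at the instanton. The parameters are therefore locally unique and depend smoothly on $s$, as long as $\eps$ and $\Nn$ are small and \eqref{eq:close} holds. Put $X=\sum_j\eps_j^2$.

\emph{Momenta.}
Let $Y^0_0=z\cdot\partial_z$ and $Y^0_i=\eps\partial_{z^i}$ for $1\le i\le4$. Let $Y^0_5,Y^0_6,Y^0_7$ be a basis of the rotations whose Euclidean dual $1$-forms have anti-self-dual differential. Put
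\[
Y_a=\zeta(z/\eps)Y_a^0,\qquad P_a=(E,\iota_{Y_a}B).
\]
Define sections $h_a$ and $\psi_a$ of $\Lambda^-\otimes\g$ by
\begin{equation}\label{eq:psi}
\ip{m}{h_a}=2\ip{m^{ik}}{B^+_{lk}}\nabla_iY_a^l\quad(m\in\Lambda^-\otimes\g),\qquad \nabla^*\nabla\psi_a=h_a,\quad \psi_a|_{\partial\Bl_j(4\delta)}=0 .
\end{equation}
The corrected momenta and the corrected logarithmic scale are
\begin{equation}\label{eq:p}
p_a=\frac{P_a-(\partial_s\beta,\chi\psi_a)}{\eps^2},\qquad \ell=\log\eps+\frac1{g_0}\Big(p_0+\frac{(\beta,\chi\psi_0)}{\eps^2}\Big),
\end{equation}
where $g_0=\int_{\R^4}\zeta|\iota_{Y^0_0}B_{I_1}|^2\,dz$. We collect all corrected momenta in $p\in\R^{8N}$.

\begin{definition}\label{def:control}
Fix $m_0\ge1$. A smooth solution on $\Dm\cap\{s\in J\}$ is \emph{$\nu$-controlled} if it has parameters $(\eps_j,y_j)$ depending smoothly on $s$ and, for all $s\in J$,
\[
\Nn,\ X,\ |p|\le\nu,\qquad \eps_j\ge\nu^{m_0},\qquad \dist(y_j,y_j^*)\le\nu^{1/4}.
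\]
\end{definition}

In Sections~\ref{sec:slice}--\ref{sec:rad} all solutions are $\nu$-controlled. Constants may depend on $m_0$, and $o(\cdot)$ refers to $\nu\to0$, uniformly over such solutions.

\section{Preliminaries}\label{sec:pre}

\subsection{Small curvature}

We use Uhlenbeck's theorem \cite{Uhl82a}: a connection with small $L^2$ curvature on a $4$-ball has a gauge with $d^*A=0$ and $\norm A_{H^1}\lesssim\norm B$.

\begin{lemma}\label{lem:gauge}
Let $A$ be a smooth connection on a fixed $4$-dimensional domain, with $\eta:=\norm B+\norm{\nabla B^-}$ small. On each relatively compact simply connected subdomain there is a smooth gauge with $\norm A_{H^2}\lesssim\eta$. Two such gauges differ by a map within $O(\eta)$ of a constant in $H^3\subset C^0$.
\end{lemma}

\begin{proof}
In Uhlenbeck's gauge, $d^*A=0$ and $(dA+A\wedge A)^-=B^-$. For a cutoff $\chi$ this gives
\[
\norm{\chi A}_{H^2}\lesssim\eta+\norm A_{L^4}\norm{\nabla(\chi A)}_{L^4},
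\]
and the last term is absorbed. A transition function satisfies $dg=gA-A'g$, which proves the last claim. It therefore has the form $g_0e^\xi$ with $g_0$ constant and $\xi=O(\eta)$ in $H^3$. We remove the constants using simple connectivity and glue by cutting off $\xi$.
\end{proof}

\begin{lemma}[Weak fields]\label{lem:weak}
Let $\mathcal O$ be a ball in a smooth spacelike hypersurface, and let $K$ be a compact subset of the interior of its domain of dependence. Smooth data on $\mathcal O$ with $\eta:=\norm F+\norm{\nabla_{t,x}F}$ small have a smooth development on $K$. In a suitable gauge,
\[
\norm{\partial^{\le2}A}_{L^\infty L^2}+\norm A_{L^2_tL^\infty_x}\lesssim\eta ,
\]
where the first norm refers to any fixed spacelike foliation.
\end{lemma}

\begin{proof}
This is the classical subcritical theory. Use Lemma~\ref{lem:gauge}, cut off the data, and solve the reduced Lorenz gauge system $\Box A=O(A\,\partial A+A^3)$ by iteration. The energy and Strichartz estimates \cite{KT98} bound the stated norms by the $H^2\times H^1$ norm of the data and the spacetime $H^1$ norm of $\Box A$. The nonlinearity is quadratically small in the latter norm, since $A\,\partial^2A\in L^2L^\infty\cdot L^\infty L^2$ and $H^1\subset L^4$. Smoothness persists, and the gauge condition propagates in the domain of dependence.
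\end{proof}

Smooth solutions are unique up to gauge in the domain of dependence and depend continuously on the data. By rescaling, Lemma~\ref{lem:weak} continues a smooth solution for as long as $F$ and $\nabla_{t,x}F$ stay locally bounded in $L^2$ on the slices.

\subsection{Model operators}

\begin{lemma}[Neck]\label{lem:cylinder}
Let $\phi$ be a function on $\R$ with $|\phi'|\le3/2$. Compactly supported self-dual forms $b$ on the cylinder $\R\times S^3$ satisfy $\norm{e^\phi b}_{H^1}\lesssim\norm{e^\phi db}$.
\end{lemma}

\begin{proof}
Write $b=d\varrho\wedge v+*_{S^3}v$. Then $|db|^2=|\partial_\varrho v-\operatorname{curl}v|^2+|\dv v|^2$. The divergence controls the exact part of $v$. On coexact forms the eigenvalues of curl have modulus at least $2$, so $\norm{(\partial_\varrho-\operatorname{curl})v}\ge2\norm v$. Conjugation by $e^\phi$ costs at most $\frac32\norm v$. The derivatives follow by ellipticity.
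\end{proof}

\begin{lemma}[Core]\label{lem:kernel}
For $I=I_1$ on Euclidean $\R^4$ and $\g$-valued $1$-forms $u\in\dot H^1$,
\[
\norm{\nabla_Iu}\lesssim\norm{(D_Iu)^-}+\norm{D_I^*u}+\sum_a|(u,\iota_{Y_a}B_I)| .
\]
\end{lemma}

\begin{proof}
By the Weitzenb\"ock formula, $\norm{\nabla_Iu}^2$ is bounded by the squares of the first two terms and the compact form $\int|B_I||u|^2$. So it suffices to show that the eight functionals separate the kernel of $(D_I^-,D_I^*)$.

Near infinity, a kernel element solves the flat system with a source $O(r^{-3}|u|)\in L^{1+}$. Hence it lies in $L^2$. The $L^2$ kernel has dimension eight \cite{AHS78,BCL77}. It contains the forms $\iota_{Y_a^0}B_I$: each $Y^0_a$ is conformal Killing, and $D_I^*\iota_YB_I=\pm\ip{dY^\flat}{B_I}=0$ for $Y=Y^0_a$. These forms are independent, and the Gram matrix
\begin{equation}\label{eq:Gram}
G_{ab}=\int\zeta\,\ip{\iota_{Y_a^0}B_I}{\iota_{Y_b^0}B_I}\,dz
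\end{equation}
is positive definite.
\end{proof}

\section{Estimates on a slice}\label{sec:slice}

\subsection{Structure of a bubble}

The next lemma is a form of the neck analysis of \cite{Uhl82b,Rad93} for almost self-dual connections.

\begin{lemma}\label{lem:structure}
There is $\vartheta=o(1)$ with the following property. Put
\[
\alpha_R=\vartheta\min\{(R/\eps)^{1/4},(\eps/R)^{5/4}\}+\nu R .
\]
On each slice there is a gauge on $\Bl_j(5\delta)$ in which $A=I+a$ and
\begin{equation}\label{eq:structure}
\sum_{i\le2}R^{i-1}\norm{\nabla_I^ia}_{L^2(\Omega_R)}\lesssim\alpha_R\qquad(R\ge\eps).
\end{equation}
For $R=\eps$ the bound holds on the whole ball $\{r<\eps\}$. Consequently, for all $R$,
\begin{equation}\label{eq:structure2}
\norm a_{\dot H^1(\Omega_R)}+R\norm{B-B_I}_{L^4(\Omega_R)}\lesssim\alpha_R,\qquad \sum_R\alpha_R=o(1),\qquad\norm a\lesssim\vartheta\eps+\nu ,
\end{equation}
and the left side of \eqref{eq:close} is $o(1)$.
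\end{lemma}

\begin{proof}
We argue along a sequence with $\nu\to0$.

\emph{Step 1: Core.} Rescale by $\eps$. Then $\beta\to0$ in $H^1_{loc}$, and \eqref{eq:close} makes the energy small on small balls. By Lemma~\ref{lem:gauge} and the elliptic system in its proof, a subsequence converges modulo gauge, strongly in $H^2_{loc}$. The limit is a self-dual connection on $\R^4$ whose energy is within $\eta_0$ of that of $I_1$. It extends to $S^4$ \cite{Uhl82b} with charge one, so it is a translate and dilate of $I_1$ \cite{AHS78}. By \eqref{eq:moments} and \eqref{eq:close}, it is $I_1$.

\emph{Step 2: Neck.} For a large fixed $L$, the energy is small on $\{r\ge L\eps\}$. Apply Lemma~\ref{lem:gauge} on each dyadic annulus and glue. This gives a gauge on the neck in which $A$ is small in $L^4(\Omega_R)$, uniformly in $R$. Lemma~\ref{lem:cylinder} therefore holds there with $D$ in place of $d$.

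Apply it to $B^+$, cut off at both ends of the neck, with $\phi=-\frac32|\log(r/R)|$. We have $DB^+=-D\beta$, and the rescaled norm of $D\beta$ on $\Omega_{R'}$ is $O(\nu R')$. Hence
\[
\norm B_{L^2(\Omega_R)}\lesssim(\eps/R)^{3/2}+\nu R .
\]
By Lemma~\ref{lem:gauge}, the rescaled $H^2(\Omega_R)$ norm of $A$ in the neck gauge obeys the same bound.

\emph{Step 3: Gluing.} At $r\sim L'\eps$, the connection has size $O(L'^{-3/2})+o(1)$ both in the neck gauge and in the singular gauge of the core. Glue there and let $L'\to\infty$ slowly. The left side of \eqref{eq:structure} is then $\lesssim\min\{o(1),(\eps/R)^{3/2}\}+\nu R$, which proves \eqref{eq:structure}. The bounds \eqref{eq:structure2} follow, using $H^2\subset W^{1,4}\cap L^8$ for $R<\eps$.
\end{proof}

The section $h_a$ is supported in $\{r<2\eps\}$, and $\norm{h_a}_{L^4}\lesssim\eps^{-1}$. Kato's inequality and the Green's function bound give a pointwise estimate for $\psi_a$. Together with Caccioppoli's inequality and $\eps\ge\nu^{m_0}$, this yields
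\begin{equation}\label{eq:psibound}
|\psi_a|\lesssim\frac{\eps^2}{(\eps+r)^2},\qquad \norm{\nabla\psi_a}_{L^2(\eps+r\sim R)}\lesssim\frac{\eps^2}{R},\qquad \norm{\psi_a}\lesssim\eps^2\nu^{-1/20}.
\end{equation}
In particular, $\ell=\log\eps+O(\nu)$.

\subsection{The electric field and the neck}

Let $\En$ be the sum over $j$ of $\norm{\nabla E}+\norm{E/r}+\norm E_{L^4}$ on $\Bl_j(4\delta)$.

\begin{lemma}\label{lem:E}
We have $\En\lesssim\nu+\sum_{j,a}\eps_j^{-2}|(\partial_s\beta,\chi_j\psi_a)|\lesssim\nu^{9/10}$.
\end{lemma}

\begin{proof}
Apply the rescaled Lemma~\ref{lem:kernel} to $\chi E$. We have $(DE)^-=\partial_s\beta$, and the Euclidean divergence of $E$ is $O(r|E|)$. Replacing $I$ by $A$, and the Euclidean pairings by $P_a$, costs $o(1)\En$. The term $\norm{r\chi E}$ is absorbed because $\delta$ is small. Hence $\En\lesssim\Nn+\sum\eps^{-2}|P_a|$. Now use \eqref{eq:p} and \eqref{eq:psibound}.
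\end{proof}

On Euclidean $\R^4$ a decaying self-dual form is determined by its differential: $b=\Tt'db$, where $\Tt'$ is a homogeneous Fourier multiplier of order $-1$. Put $\Tt=\Tt'd$. In the singular gauge $A\in W^{1,1}\cap L^2$, so $dB=d(A\wedge A)$ in distributions across the centre. Therefore
\begin{equation}\label{eq:representation}
\chi B^+=\Tt(\chi A\wedge A)-\Tt(\chi\beta)+\Tt'\big(d\chi\wedge(B-A\wedge A)\big).
\end{equation}
Since $|I|\lesssim1/r$, Hardy's inequality bounds $\chi\beta$ in the flat $H^1$ norm by $C\Nn$. The last two terms of \eqref{eq:representation} are thus $O(\Nn)+o(\nu)$ in $H^1_{loc}$.

\begin{lemma}\label{lem:neck}
We have $\norm{\chi E}\lesssim\Nn+o(\nu)$. For fixed $\delta'>0$, the forms $E,B$ and their first covariant derivatives in $s$ and $z$ are bounded in $L^2(\Bl_j(\delta)\setminus\Bl_j(\delta'))$ by $C_{\delta'}(\Nn+X)+o(\nu)$.
\end{lemma}

\begin{proof}
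By Lemma~\ref{lem:structure}, $\norm A^2\lesssim\eps^2+\nu^2$, and $A\wedge A$ is $o(\nu)$ in $H^1$ away from the centre. The kernel of $\Tt$ is smooth off the diagonal, so \eqref{eq:representation} gives the bound for $B$.

Next, $(d^-,d^*)E=(\partial_s\beta,0)+O(|A||E|)$ across the centre, and
\begin{equation}\label{eq:AE}
\big\||A||E|\big\|_{L^{4/3}}\lesssim\nu^{1/2}\En=o(\nu).
\end{equation}
Thus $\chi E$ is $O(\Nn)+o(\nu)$ in $W^{1,4/3}\subset L^2$. Interior regularity gives the $H^1$ bound away from the centre. The $s$-derivatives are given by \eqref{eq:system}.
\end{proof}

\section{Modulation}\label{sec:mod}

\begin{lemma}\label{lem:modulation}
We have $|\eps'|+|y'|\lesssim\eps\En$. Put
\[
\Gamma_a=\eps^{-2}\big(\beta,\,[\nabla^*\nabla,\chi]\psi_a-4\chi\psi_a\big).
\]
Then $|\Gamma_a|\lesssim\Nn$ and
\begin{equation}\label{eq:modulation}
p_a'-p_a=\Gamma_a+o(\nu),\qquad \ell'=\Gamma_0/g_0+o(1)\En+o(\nu).
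\end{equation}
In particular, $|p'-p|\le C_1\Nn+o(\nu)$ for a constant $C_1\ge1$.
\end{lemma}

\begin{proof}
\emph{Step 1: Scale and position.} For a fixed test function $\phi$, the Bianchi identity gives
\[
\frac d{ds}\int\phi\,q=-2(E,\iota_{\nabla\phi}*B).
\]
Differentiating \eqref{eq:moments} therefore gives $|\eps'|+|y'|\lesssim\eps\En$. In the first condition of \eqref{eq:moments}, the coefficient of $y'/\eps$ is $o(1)$ by radial symmetry. The coefficient of $\eps'/\eps$ is $\int\zeta r^2q_1+o(1)=2g_0+o(1)$. Hence
\begin{equation}\label{eq:scale}
\frac{\eps'}{\eps}=-\frac{P_0}{g_0\eps^2}+o(1)\En .
\end{equation}

\emph{Step 2: Momentum balance.} By \eqref{eq:system},
\[
P_a'-P_a=-(D^*B,\iota_{Y_a}B)+(E,\iota_{Y_a}DE)+(E,\iota_{\partial_sY_a}B).
\]
After integration by parts using $D^*E=0$, the second term is $O(\int|\nabla Y_a||E|^2)=O(\eps^2\En^2)$. The third has the same size. The first is minus the integral of $\nabla Y_a$ against the stress tensor $\ip{B_{ik}}{B_l{}^k}-\frac12h_{il}|B|^2$. In four dimensions this tensor equals $2\ip{\beta_{ik}}{(B^+)_l{}^k}$. Thus
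\begin{equation}\label{eq:balance}
P_a'-P_a=-(\beta,h_a)+O(\eps^2\En^2).
\end{equation}

\emph{Step 3: The corrector.} By \eqref{eq:psi} and \eqref{eq:wave},
\[
-(\beta,h_a)=(\partial_s^2\beta-\partial_s\beta,\chi\psi_a)+\eps^2\Gamma_a+O\big((\En^2+\Nn^2)\norm{\psi_a}\big).
\]
Differentiating \eqref{eq:psi} gives $\nabla^*\nabla\partial_s\psi_a=\partial_sh_a+2[E^k,\nabla_k\psi_a]$, where $\norm{\partial_sh_a}\lesssim\En$. By \eqref{eq:psibound} and H\"older's inequality, the right side is $O(\eps^{4/n-2}\En)$ in $L^n$ for $1<n<4/3$. The Green's operator maps $L^n$ to $L^2$. Taking $n$ close to $1$ gives
\[
\norm{\partial_s\psi_a}\lesssim\eps^2\nu^{-1/20}\En .
\]
Now differentiate \eqref{eq:p} and use \eqref{eq:balance} and \eqref{eq:scale}. All quadratic errors are $O(\nu^{9/5-1/20})=o(\nu)$, so \eqref{eq:modulation} follows. The bound on $\Gamma_a$ follows from \eqref{eq:psibound} and Hardy's inequality.
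\end{proof}

On a bounded $s$-interval, $\eps$ and $y$ therefore change by $o(\eps)$. On such intervals we may freeze them in the definition of $z$, $r$, $I$ and $\Omega_R$.

\section{Linear estimates}\label{sec:lin}

\subsection{Energy estimate}

\begin{lemma}\label{lem:energy}
For $s'\le s$,
\[
\Nn(s)\le Ce^{C(s-s')}\Big(\Nn(s')+\sup_{[s',s]}X+o(\nu)\Big).
\]
If $s-s'\ge1$, the first integral in $\Nn(s')$ may be restricted to $|x|\le3t$.
\end{lemma}

\begin{proof}
The Cartesian components of the curvature satisfy $\nabla^\mu\nabla_\mu F=O(|F|^2)$. Use the covariant energy identity with multiplier $\partial_t$, cut off between $\Bl_j(\delta/2)$ and $\Bl_j(\delta)$. For $\beta$, use \eqref{eq:wave} with multiplier $\chi_j^2\partial_s$. Add the squared $L^2$ norms to both energies.

The square root of the sum is comparable to $\Nn$, up to $CX+o(\nu)$, by Lemma~\ref{lem:neck}. The same lemma controls the cutoff terms. The cubic terms are $O(\nu\En^2+\nu^2\En+\nu^3)=o(\nu^2)$. We integrate over the causal past of $\Sigma_s\cap\Dm$, where the lateral flux has the good sign, and apply Gronwall's inequality. For $s-s'\ge1$ this region meets $\Sigma_{s'}$ inside $\{|x|\le3t\}$.
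\end{proof}

\subsection{Morawetz estimate}

On $J\times\{r<\delta\}$, with $J$ bounded and the parameters frozen, define
\[
\norm u_{LE(J)}=\sup_RR^{-1/2}\big\||\partial_su|+|\nabla u|+|u|/r\big\|_{L^2(J\times\Omega_R)},\qquad \norm g_{LE^*(J)}=\sum_RR^{1/2}\norm g_{L^2(J\times\Omega_R)} .
\]
Here $R$ ranges over all dyadic scales below $\delta$, including those below $\eps$. The next proof checks that the instanton satisfies a repulsivity condition of the kind introduced in \cite{FV09}.

\begin{lemma}\label{lem:Morawetz}
Let $J'$ be a compact interval in the interior of $J$. Smooth sections $u$ of $\Lambda^-\otimes\g$ satisfy
\[
\norm u_{LE(J')}\lesssim\norm u_{H^1(J\times\{r<\delta\})}+\norm{\Lo_Au}_{LE^*(J)} .
\]
The same holds with the frozen instanton $I$ in place of $A$. In particular,
\begin{equation}\label{eq:betaLE}
\norm\beta_{LE(J')}+\norm\En_{L^2(J')}\lesssim\nu .
\end{equation}
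\end{lemma}

\begin{proof}
Since $L^2\subset LE^*$, we may assume that $u$ has compact support. In an orthonormal frame,
\[
w^2\partial_s^2u-\Delta_Au=w^2\Lo_Au+O(|u|+|\partial_su|+|\nabla u|),
\]
where $\Delta_A$ is the Euclidean covariant Laplacian. Write $\nabla_\perp$ for the angular derivatives. Pairing with $\nabla_ru+\frac3{2r}u$ gives
\begin{equation}\label{eq:Morawetz}
\iint\frac{|\nabla_\perp u|^2}{r}+\frac34\frac{|u|^2}{r^3}-\big|[\iota_{\partial_r}B,u]\big|\,|\nabla_\perp u|\ \lesssim\ \norm u_{H^1}^2+\norm u_{LE}\norm{\Lo_Au}_{LE^*}.
\end{equation}
The terms containing $\partial_rw$ or $E$ are bounded by $\norm u_{H^1}^2$, because $\norm E_{L^4}\le1$.

At each time, compare $B$ with the instanton of Lemma~\ref{lem:structure}. By \eqref{eq:bracket}, the contribution of the instanton to $|[\iota_{\partial_r}B,u]|$ is at most
\[
(1+o(1))\frac{4\sqrt2\,\eps^2}{(\eps^2+r^2)^2}|u|\le(\sqrt2+o(1))\frac{|u|}{r^2}.
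\]
The quadratic form $a^2-\sqrt2\,ab+\frac34b^2$ is positive definite. By \eqref{eq:structure2}, the remainder contributes at most $C\sum_R\alpha_R\norm u_{LE}^2=o(1)\norm u^2_{LE}$. So \eqref{eq:Morawetz} controls its first two terms, up to this error.

Next use the multiplier $k\nabla_ru+\frac12\dv(k\partial_r)u$ with $k=r/(r+R)$. It yields $\iint k'|\nabla_ru|^2$, and the other terms are already controlled, because $|\Delta\dv(k\partial_r)|\lesssim r^{-3}$. Finally, the multiplier $k'u$ yields $\iint k'|\partial_su|^2$. Take the supremum over $R$ and absorb the error.

The bound on $\beta$ follows from \eqref{eq:wave}. The bound on $\En$ follows from Lemma~\ref{lem:E}, since $\eps^{-2}|(\partial_s\beta,\chi\psi_a)|\lesssim\sum_R\norm{\partial_s\beta}_{L^2(\Omega_R)}$.
\end{proof}

\section{The radiation field}\label{sec:rad}

The following proposition is the main step.

\begin{prop}\label{prop:main}
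There is $C_0$ with the following property. For every $\kappa>0$ there are $S\ge2$ and $\nu_0>0$ such that any $\nu$-controlled solution on $[s-S,s]$ with $\nu\le\nu_0$ satisfies
\begin{equation}\label{eq:decay}
\Nn(s)\le C_0X(s)+\kappa\nu .
\end{equation}
Moreover, for some $O\in SO(\g)^N$ and all $j$,
\begin{equation}\label{eq:law}
\Big|\ell_j(s-1)-\ell_j(s-2)+\sum_kM_{jk}(O)\,\eps_k(s-2)^2\Big|\le\kappa\nu .
\end{equation}
Suppose in addition that the $y_j$ and $y_j^*$ lie on the real axis, and that the solution is invariant up to gauge under all rotations $x\mapsto qx\bar q$, $|q|=1$. Then one can take $O_1=\dots=O_N$.
\end{prop}

By scaling we may take $s=0$. It suffices to consider a sequence of solutions with $\nu\to0$ and $S\to\infty$, and to prove the claims with errors $o(\nu)$ along a subsequence. We pass to subsequences freely.

Throughout this section, $J$ is an arbitrary compact subinterval of $(-\infty,0)$ containing $-1$. We freeze the parameters at $s=-1$ and put $c_j=\lim\eps_j^2/\nu$. Let $\Uu$ be the region $\{|x|<4t,\ s<0\}$ with the worldlines removed.

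\subsection{Choice of gauge}

At $s=-1$, glue the gauges of Lemma~\ref{lem:structure} to a gauge from Lemma~\ref{lem:gauge} on the rest of $\{|x|\le4t\}$. Extend by $A_s=0$. On $\Bl_j(4\delta)$ we then have
\[
A=O_j(I+a),\qquad \partial_sa=O_j^{-1}E,
\]
with constant rotations $O_j$ of $\g$. These converge, and we use the same letters for their limits. When working near one bubble we remove $O_j$ by a constant gauge transformation.

\begin{lemma}\label{lem:frozen}
\begin{enumerate}
\item[(a)] $\sum_R\sup_J\norm a_{\dot H^1(\Omega_R)}=o(1)$ and $\sup_J\norm a=o(\nu^{1/2})$.
\item[(b)] For each fixed smooth section $v$ of $\Lambda^-\otimes\g$,
\[
\sum_R\sup_J\norm{\nabla_A^*\nabla_A(f_\eps v)-f_\eps\nabla_0^*\nabla_0v}_{L^2(\Omega_R)}=o(1).
\]
\item[(c)] Locally in $\Uu$, we have $A\to0$ in $L^\infty L^4$. Up to an error $o(1)$ in $H^1$, the sequence $F/\nu$ is bounded in $H^1$ and its flat d'Alembertian tends to zero in $L^2$.
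\item[(d)] In the symmetric case, the limits $O_j$ are all equal.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:E}, $a$ changes by $O(\nu^{9/10})$ in $L^2$ and in each $\dot H^1(\Omega_R)$. Here the difference $\nabla_AE-\nabla_IE=[a,E]$ is handled by Gronwall's inequality. This proves the $L^2$ bound. It also suffices for the $O(|\log\nu|)$ scales $R\ge\eps$.

For smaller scales we use a weight. Fix $s$, rescale to $\eps=1$, and use the regular gauge of the core, in which $A$ is bounded in $H^2$. Apply the Calder\'on--Zygmund estimate with the $A_2$ weight $r^{-1/2}$ to $(d^-,d^*)(\zeta E)$, and then the weighted Hardy inequality. Scaling back,
\[
\big\|(\eps/r)^{1/4}(|\nabla E|+|E|/r)\big\|_{L^2(r<\eps)}\lesssim\norm{(\eps/r)^{1/4}\partial_s\beta}_{L^2(r<2\eps)}+\En .
\]
By \eqref{eq:betaLE}, the right side is $O(\nu)$ in $L^2(J)$. This gains the summable factor $(R/\eps)^{1/4}$.

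(b) By \eqref{eq:harmonic}, the difference for $A=I$ is $O(\eps^2(\eps+r)^{-3})$, which contributes $O(\eps)$ to the sum. The remaining terms are $O(|\nabla_Ia|+|a|/r+|a|^2)$, so (a) applies.

(c) By Lemma~\ref{lem:neck}, Lemma~\ref{lem:weak} applies locally in $\Uu$ with $\eta=O(\nu)$. In its gauge, $F/\nu$ is bounded in $L^\infty H^1$ and
\[
\Box F=O(|A||\partial F|+|\partial A||F|+|A|^2|F|)=O(\nu^2)\quad\text{in }L^2 .
\]
The transformation $g$ to our gauge is obtained by integrating $A_s$ from $s=-1$ through finitely many such patches. Since $A_s=O(\nu)$ in $L^2L^\infty\cap L^\infty H^2$, the map $g$ is uniformly within $O(\nu)$ of a constant, and $\partial g=O(\nu)$ in $L^\infty L^4$.

(d) Fix $q$, and let $k$ be the gauge transformation taking $A$ to its pullback under the rotation at $s=-1$. Write $O_j=\Ad(o_j)$. The pullback of $I$ is $\Ad(q)I$. Hence $\tilde k=\bar q\,\bar o_jk\,o_j$ takes $I+a$ to $I+a'$, where $a'$ obeys the same bounds as $a$. Thus $|\nabla_I\tilde k|\le|a|+|a'|$.

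Since $I$ is irreducible, $\tilde k=\pm1+o(1)$ in the core. The oscillation of $|\tilde k\mp1|$ on $\Omega_R$ is $O(\alpha_R)$ by Morrey's inequality, so the same holds throughout the neck. Away from the bubbles, $k$ is almost constant. In the limit, $O_j\Ad(q)O_j^{-1}$ is therefore independent of $j$, for every $q$. The centre of $SO(3)$ is trivial, so the $O_j$ agree.
\end{proof}

\subsection{The weak limit}

\begin{lemma}\label{lem:limit}
In $H^1_{loc}(\Uu)$, the sequence $F/\nu$ converges weakly to $\Phi:=\sum_kc_kO_k\Phi_k$.
\end{lemma}

\begin{proof}
A weak limit $\tilde\Phi$ solves Maxwell's equations in $\Uu$, and the quantity \eqref{eq:N} formed from it is bounded uniformly in $s<0$.

Near $y_j^*$, the $\beta$-component of $\tilde\Phi$ is in $L^\infty H^1$. Its electric part is in $L^\infty L^2$ by Lemma~\ref{lem:neck}. By \eqref{eq:AE} it solves the flat elliptic system across the centre, so it is also in $L^\infty H^1$.

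For $B^+$ we use \eqref{eq:representation}. By Lemma~\ref{lem:frozen}(a) and $\norm I\lesssim\eps$, we have $\chi A\wedge A-I\wedge I=o(\nu)$ in $L^1$. Also $\Tt(I\wedge I)=B_I$, and $\eps^{-2}B_I\to d(r^{-2}\theta)$ away from the centre. So the self-dual part of $\tilde\Phi$ equals $c_jO_jd(r^{-2}\theta)$ modulo $L^\infty H^1$.

It follows that $\tilde\Phi-\Phi$ is an $H^1_{loc}$ Maxwell field across the worldlines. Its Cartesian components solve the free wave equation, with energy $O(e^{2s})$ on $\Sigma_s\cap\{|x|<4t\}$. This energy is nonincreasing in $s$. Letting $s\to-\infty$ shows that $\tilde\Phi-\Phi$ is constant. The uniform $L^2$ bound shows that the constant is zero.
\end{proof}

Let $\beta_\infty$ be the anti-self-dual part of $\Phi$ near $y_j^*$. It is smooth and independent of $s$, and $\nabla_0^*\nabla_0\beta_\infty=4\beta_\infty$. Put
\[
u=\beta/\nu-f_\eps\beta_\infty .
\]
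This section is smooth in the regular gauge of the core. By \eqref{eq:wave}, \eqref{eq:betaLE}, Lemma~\ref{lem:frozen}(b) and Rellich's theorem,
\begin{equation}\label{eq:u}
u\to0\text{ in }L^2_sL^3,\qquad \norm u_{H^1}+\norm u_{LE(J)}\lesssim1,\qquad \norm{\Lo_Au}_{LE^*(J)}\to0 .
\end{equation}

\subsection{The defect measure}

We use the following properties of microlocal defect measures \cite{Ger91,Tar90}.
\begin{itemize}
\item Suppose $v_n\rightharpoonup0$ in $H^1_{loc}$ and $\Box v_n\to0$ in $L^2_{loc}$. Then the defect measure of $\partial_tv_n$ is carried by null covectors and is invariant under translation along null rays, parametrised by $t$. If it vanishes, $v_n\to0$ in $H^1_{loc}$.
\item Suppose a first order operator maps a weakly null sequence in $L^2$ to zero strongly in $H^{-1}_{loc}$. Then its symbol annihilates the matrix valued defect measure.
\item If two weakly null sequences in $L^2$ have mutually singular defect measures, their product tends to zero in distributions.
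\end{itemize}
Let $\mu$ be the defect measure of $\partial_t(F/\nu-\Phi)$ in $\Uu$.

\begin{lemma}\label{lem:rays}
The measure $\mu$ is carried by rays which meet a worldline in their past.
\end{lemma}

\begin{proof}
A ray that meets no worldline in its past stays in $\Uu$ as $t\to\infty$. So do all nearby rays, because the worldlines are timelike. Let $\mathcal O$ be a small neighbourhood in phase space of a point on this ray. The region $T\le t\le2T$ contains $\gtrsim T$ disjoint translates of $\mathcal O$ along the flow. For large $T$ they lie outside the balls $\Bl_j(\delta)$. By \eqref{eq:N}, their total mass is $O(T^{-1})$. Hence $\mu(\mathcal O)=0$.
\end{proof}

We shall use the following virial argument twice. For a section $\phi$ put
\[
e=\tfrac12(|\partial_s\phi|^2+|\nabla\phi|^2),\quad \pi_i=-\ip{\partial_s\phi}{\nabla_i\phi},\quad \Theta_{ik}=\ip{\nabla_i\phi}{\nabla_k\phi}+\tfrac12h_{ik}(|\partial_s\phi|^2-|\nabla\phi|^2).
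\]
A direct computation gives
\[
\partial_se+\dv\pi=|\partial_s\phi|^2+O(\mathcal R),\qquad \partial_s\pi+\dv\Theta=\pi+O(\mathcal R+|B||\phi||\nabla\phi|),
\]
where $\mathcal R=(|\Lo_A\phi|+(1+|E|)|\phi|)(|\partial_s\phi|+|\nabla\phi|)$.

Let $\phi$ be a sequence with the properties \eqref{eq:u}, and keep the names $e,\pi,\Theta$ for the limit measures. Then $\mathcal R\to0$ in $L^1$. Pairing the equation with $\phi$ gives $|\partial_s\phi|^2-|\nabla\phi|^2\rightharpoonup0$, so $\operatorname{tr}\Theta=e$.

Let $\rho$ be the distance from a point of $\Hy$ and let $U=\cosh\rho$, so that $\nabla^2U=Uh$. Assume that
\begin{equation}\label{eq:noforce}
\iint|\nabla U||B||\phi||\nabla\phi|\to0 .
\end{equation}
Then for every constant $c$,
\begin{equation}\label{eq:virial}
\partial_s\big((U-c)e-\pi\cdot\nabla U\big)+\dv\mathcal J=-ce,\qquad \mathcal J=(U-c)\pi-\Theta\nabla U .
\end{equation}

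\begin{lemma}\label{lem:virial}
Let $\rho_0<\rho_1$ and $0<c<e^{-\rho_1}$. Suppose that \eqref{eq:virial} holds on $(-\infty,0)\times\{\rho<\rho_1\}$, and that the mass of $e$ on unit $s$-intervals is uniformly bounded. If $\mathcal J\cdot\nabla\rho\ge0$ for $\rho>\rho_0$, then $e=0$ for $\rho\le\rho_0$.
\end{lemma}

\begin{proof}
We have $|\pi|\le e$ and $U-|\nabla U|=\exp(-\rho)$, so the density in \eqref{eq:virial} is comparable to $e$. Let $\mathcal Q(s)$ be its integral against a nonincreasing cutoff in $\rho$ that equals $1$ near $\{\rho\le\rho_0\}$. Then $\mathcal Q'\le-c'\mathcal Q$ in distributions, with $c'>0$. Since $\mathcal Q\ge0$ has bounded averages as $s\to-\infty$, it vanishes.
\end{proof}

\subsection{No momentum is exchanged with the bubbles}

\begin{lemma}\label{lem:force}
Near each bubble, $\iint_{J\times\{r<\delta\}}|B||u||\nabla u|\to0$.
\end{lemma}

\begin{proof}
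A pair of unit quaternions $(q_1,q_2)$ acts by $z\mapsto q_1z\bar q_2$ and by $\Ad(q_1)$ on $\g$. This action preserves $I$ and $h$. Let $\Pi$ be the projection of sections of $\Lambda^-\otimes\g$ onto the isotypic components with Casimir eigenvalue at most $L^2$. It commutes with $\Lo_I$, $\partial_s$ and $\nabla_{I,r}$. On each sphere it is the same orthogonal projection, of finite rank and with smooth kernel. Fix $L$ and put $\phi=\Pi u$.

\emph{Step 1: The equation for the low modes.} We have
\[
(\Lo_I-\Lo_A)u=O(|a||\nabla u|+|\nabla_Ia||u|+|a|^2|u|).
\]
The projection $\Pi$ maps $L^1(S^3)$ to $L^2(S^3)$. The one dimensional Sobolev inequality in $r$ gives
\[
\sup_{R/2<r<R}\norm{v(r\,\cdot)}_{L^2(S^3)}\lesssim R^{-1}\norm v_{\dot H^1(\Omega_R)}.
\]
Apply this to $a$ in the first term and to $u$ in the other two. We obtain
\[
\norm{\Pi(\Lo_I-\Lo_A)u}_{L^2(\Omega_R)}\lesssim_LR^{-1}\norm a_{\dot H^1(\Omega_R)}\norm u_{\dot H^1(\Omega_R)} .
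\]
By Lemma~\ref{lem:frozen}(a) and \eqref{eq:u}, $\Lo_I\phi\to0$ in $LE^*(J)$. Thus $\phi$ has the properties \eqref{eq:u} for the connection $I$.

\emph{Step 2: The low modes are outgoing.} Let $V=\partial_s+\nabla_{I,n}$, where $n$ is the outward unit radial field. Let $\tilde\chi(s,r)$ be a cutoff supported in $\{0<r<\delta\}$. Then
\begin{equation}\label{eq:pairing}
\iint|\tilde\chi V\phi|^2=\iint\ip{\tilde\chi Vu}{\tilde\chi V\phi}.
\end{equation}
The angular derivatives of $V\phi=\Pi Vu$ are bounded in $L^2$, so its defect measure is carried by covectors with no angular part. Moreover $V\phi$ is bounded in $L^2_{s,r}L^\infty(S^3)$. Its measure therefore gives no mass to any finite set of directions $z/r$.

The defect measure of $Vu$ is bounded by $\mu$ times the square of the symbol of $V$. That symbol vanishes on outgoing radial rays. By Lemma~\ref{lem:rays}, incoming radial rays carry mass only if they come from another worldline. They then lie on one of the $N-1$ geodesics joining $y_k^*$ to $y_j^*$.

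The two defect measures are thus mutually singular, and \eqref{eq:pairing} tends to zero. The angular derivatives of $\phi$ also tend to zero away from the centre, since $\phi\to0$ in $L^2$ and $\Pi$ has finite rank.

\emph{Step 3: The low modes vanish.} Let $\rho$ be the distance from the frozen centre. Then $|\nabla U||B_I|\lesssim\eps/r^2$ and $|\nabla U||B_I|\lesssim r/\eps^2$. Summing over dyadic annuli, the $LE$ bound gives \eqref{eq:noforce} with $B=B_I$.

By Step 2, $\pi=e\nabla\rho$ and $\Theta=e\nabla\rho\otimes\nabla\rho$ away from the centre. Hence $\mathcal J\cdot\nabla\rho=(\exp(-\rho)-c)e\ge0$. Lemma~\ref{lem:virial} shows that $\phi\to0$ in $H^1_{loc}$. Lemma~\ref{lem:Morawetz} then shows that $\phi\to0$ in $LE(J)$ on $\{r<\delta/2\}$.

\emph{Step 4: The high modes.} The generators of the group action are bounded by $C(r|\nabla_Iu|+|u|)$. Hence $\norm{(1-\Pi)u}_{L^2(\Omega_R)}\lesssim L^{-1}R\norm u_{\dot H^1(\Omega_R)}$. Combining this with Step 3 and letting $L\to\infty$ gives
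\[
\sup_RR^{-3/2}\norm u_{L^2(J\times\Omega_R)}\to0 .
\]
At each time, split $B$ into the instanton and the remainder of Lemma~\ref{lem:structure}. The integral in the lemma is then bounded by a constant times
\[
\sum_R\frac{\eps^2R^2}{(\eps+R)^4}\,R^{-3/2}\norm u_{L^2(J\times\Omega_R)}\norm u_{LE}+\sum_R\alpha_R\norm u^2_{LE},
\]
which tends to zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

\emph{Step 1: Strong convergence.} In the inner region, away from the worldlines, consider the two sequences $B^\pm/\nu-\Phi^\pm$. They define the same measures $e,\pi,\Theta$. Indeed, $d(B/\nu)\to0$ in $L^2_{loc}$. At a null covector with spatial part $\xi\ne0$, the polarisation of the defect therefore has the form $\xi\wedge v$. The self-dual and anti-self-dual parts of such a form have equal length.

Near each worldline, extend these measures by those of $u$. Let $\rho$ be the distance from the centre of the inner region. By \eqref{eq:wave} and Lemma~\ref{lem:force}, identity \eqref{eq:virial} holds in the whole inner region.

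Choose $\rho_0$ so that $\{\rho<\rho_0\}$ contains all $y_j^*$. Away from the worldlines, a ray with unit velocity $n$ contributes to $\mathcal J\cdot\nabla\rho$ with the weight
\[
(U-c-n\cdot\nabla U)\,n\cdot\nabla\rho .
\]
Rays project to geodesics of $\Hy$, along which $\rho$ is convex. By Lemma~\ref{lem:rays}, this weight is nonnegative for $\rho>\rho_0$. Lemma~\ref{lem:virial} gives $e=0$ for $\rho\le\rho_0$.

Thus $u\to0$ in $H^1$, and the magnetic part of $F/\nu$ converges strongly in $H^1_{loc}$ there. By \eqref{eq:system}, so does the electric part. Every ray carrying $\mu$ passes through this region, so $\mu=0$.

\emph{Step 2: The radiation bound.} Restrict the first integral in \eqref{eq:N} to $|x|\le3t$. By Step 1, the integral of $(\Nn/\nu)^2$ over $[-2,-1]$ then converges to the corresponding quantity for $\Phi$. This is at most $C(\sum_jc_j)^2$. Lemma~\ref{lem:energy} now gives \eqref{eq:decay}.

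\emph{Step 3: The scale law.} By \eqref{eq:modulation} and \eqref{eq:betaLE},
\[
\ell(-1)-\ell(-2)=\frac1{g_0}\int_{-2}^{-1}\Gamma_0\,ds+o(\nu).
\]
By \eqref{eq:psibound}, the form paired with $\beta$ in $\Gamma_0$ is bounded in $L^{3/2}$. By \eqref{eq:u}, we may therefore replace $\beta$ by $\nu\beta_\infty$.

Fix $s$ and let $\Psi$ be a weak limit of $\eps^{-2}\psi_0$. Test \eqref{eq:psi} against $f_\eps v$, with $v$ smooth and compactly supported. By Lemma~\ref{lem:frozen}(b) and \eqref{eq:psibound}, the left side converges, after division by $\eps^2$, to $(\Psi,\nabla_0^*\nabla_0v)$. By Lemma~\ref{lem:frozen}(a), the limit of the right side may be computed at the Euclidean instanton $I_1$. There, for $m=v(y_j^*)$, integration by parts gives
\[
(h_0,f_1m)=2\big(D_I^*(f_1m),\iota_{Y_0}B_I\big).
\]
This linear functional of $m$ is invariant under the symmetry group of $I$, so it is a multiple of $\ip m\omega$. At $m=\omega$ it equals $12g_0$ by \eqref{eq:harmonic}, and $|\omega|^2=24$. Hence
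\[
\nabla_0^*\nabla_0\Psi=\tfrac12g_0\,\omega\,\delta_{y_j^*}.
\]
Since $\nabla_0^*\nabla_0\beta_\infty=4\beta_\infty$, integration by parts yields
\[
\big(\beta_\infty,[\nabla_0^*\nabla_0,\chi]\Psi-4\chi\Psi\big)=-\tfrac12g_0\ip{\beta_\infty(y_j^*)}{\omega}.
\]
Restoring $O_j$, the right side is $-g_0\sum_kM_{jk}(O)c_k$. This value does not depend on $\Psi$, so dominated convergence in $s$ gives \eqref{eq:law}. The symmetric case follows from Lemma~\ref{lem:frozen}(d). \qed

\section{Nonlinear solutions}\label{sec:nonlin}

We prove the two theorems together. For Theorem~\ref{thm:many} put $\alpha_j=1/2$. For Theorem~\ref{thm:rates} put $\alpha_1=1/2$ and $\alpha_2=\alpha$, and restrict throughout to rotation invariant positions, momenta and data. The symmetry is preserved by uniqueness. In that case \eqref{eq:positive} holds for $O_1=O_2$ with $c_*=3/4$, by Lemma~\ref{lem:M}.

Let $M_*$ be the maximum of $|M_{jk}(O)|$. We fix the constants in the following order:
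\begin{itemize}
\item $K_0=N+1+1/c_*$ and $m_0=2(\max_j\alpha_j+M_*K_0+2)$;
\item $C_0$ and $C_1$ from Proposition~\ref{prop:main} and Lemma~\ref{lem:modulation};
\item $S$ from Proposition~\ref{prop:main} with $\kappa=1/(16C_1)$;
\item $K_1$ large in terms of the preceding constants, and $K_2=2C_1K_1$;
\item $s_0$ large in terms of everything else.
\end{itemize}
Regard $y_j$ as a vector in normal coordinates at $y_j^*$, and put
\[
Z(s)=\big(s^{1/4}y(s),\ sp(s)/K_2\big)\in\R^{4N}\times\R^{8N}.
\]
Let $\mathbb B$ be the product of the two closed unit balls. In the symmetric case, intersect it with the invariant subspace.

\subsection{Initial data}

\begin{lemma}\label{lem:data}
There is a continuous family of smooth finite energy data on $\Sigma_{s_0}$, indexed by $Z_0\in\mathbb B$, with $\eps_j=s_0^{-\alpha_j}$, $Z(s_0)=Z_0$ and $\Nn(s_0)\le C/s_0$. The constant $C$ is independent of $K_1$ and $K_2$. The bound also holds with $\Dm$ replaced by the whole slice.
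\end{lemma}

\begin{proof}
Rescale the slice to $\Sigma_0$. Choose $y_j$ according to $Z_0$ and put $A=\sum_j\chi_jI_{\eps_j}$. After passing to the regular gauge near each centre, this is a smooth connection. Its parameters are exactly $(\eps_j,y_j)$. The form $\beta$ is supported where $d\chi_j\ne0$, and is $O(X)$ there with all derivatives.

For $b\in\R^{8N}$ put
\[
E^0=\sum_{j,a}b_{j,a}\,\chi_j\iota_{Y^0_{j,a}}B,\qquad E=E^0-D\xi,\qquad D^*D\xi=D^*E^0 .
\]
The last equation is solved in $\dot H^1$ on the whole slice, which is Euclidean outside a compact set. Taking $E$ as the normal component of $F$, the Gauss constraint holds.

Where $\chi_j=1$, only the conformal factor contributes to $D^*E^0$. Hence
\[
|D^*E^0|\lesssim|b|\,|dw|\,|Y^0|\,|B_I|\lesssim|b|\frac{\eps}{\eps+r}
\]
there, and $D^*E^0=O(|b|\eps^2)$ where $d\chi_j\ne0$. Kato's inequality and the Green's function bound give $|\xi|\lesssim|b|X^{1/2}$. By rescaled elliptic estimates, $|\nabla^k\xi|\lesssim|b|X^{1/2}(\eps+r)^{-k}$ near each bubble. At infinity, $|\nabla^k\xi|\lesssim|b|X^{1/2}|x|^{-2-k}$.

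Where $\chi_j=1$ we have $\partial_s\beta=(DE)^-=0$, because the $Y_a^0$ are conformal Killing and $(DD\xi)^-=[\beta,\xi]$. It follows that
\[
\Nn\lesssim X+|b|X^{1/2},\qquad p=(G+o(1))b,
\]
where $G$ is block diagonal with blocks \eqref{eq:Gram}. The map $b\mapsto p$ is linear, invertible and, in the symmetric case, equivariant. We solve for $b$. Then $|b|\lesssim K_2/s_0$, and the claims follow for $s_0$ large.
\end{proof}

\subsection{Bootstrap}

For $Z_0\in\mathbb B$, consider an interval $[s_0,s^*]$ on which the solution is smooth in $\Dm$, has parameters, and satisfies $Z\in\mathbb B$ and
\begin{equation}\label{eq:bootstrap}
\Nn\le K_1/s,\qquad X\le K_0/s,\qquad \eps_j\ge s^{-m_0/2}.
\end{equation}
On any subinterval of bounded length ending at $s$, the solution is $\nu$-controlled with $\nu=2K_2/s$.

\begin{lemma}\label{lem:bootstrap}
The inequalities \eqref{eq:bootstrap} and \eqref{eq:close} are strict on $[s_0,s^*]$, and $sX\ge c>0$, with $c$ independent of $s_0$ and $s^*$.
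\end{lemma}

\begin{proof}
For \eqref{eq:close} this is Lemma~\ref{lem:structure}. If $s\le s_0+S$, Lemmas~\ref{lem:energy} and~\ref{lem:data} give $\Nn\le Ce^{CS}K_0/s<K_1/s$. If $s\ge s_0+S$, then \eqref{eq:decay} gives $\Nn\le(C_0K_0+K_1/4)/s<K_1/s$.

Put $\tilde\eps_j=e^{\ell_j}=(1+O(K_2/s))\eps_j$. Let $\kappa'>0$ be a small constant, and apply Proposition~\ref{prop:main} again with $\kappa=\kappa'/K_2$. This gives $S'$ such that, for $s_0+S'\le s\le s^*-2$,
\begin{equation}\label{eq:discrete}
\ell_j(s+1)-\ell_j(s)=-\sum_kM_{jk}(O(s))\,\tilde\eps_k(s)^2+O(\kappa'/s).
\end{equation}
On intervals of length $S'+2$ the scales change by a factor $1+o(1)$ as $s_0\to\infty$. So it suffices to follow \eqref{eq:discrete} in unit steps.

Let $\Xi=s\sum_j\tilde\eps_j^2$. By \eqref{eq:discrete} and \eqref{eq:positive},
\[
1-2M_*\Xi-O(\kappa')\le s\big(\log\Xi(s+1)-\log\Xi(s)\big)\le1-2c_*\Xi+O(\kappa').
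\]
Thus $\Xi$ decreases when $\Xi\ge1/c_*$ and increases when $\Xi\le1/(4M_*)$. Initially $\Xi\in[1,N]+o(1)$. This gives $c\le sX<K_0$.

Finally, \eqref{eq:discrete} gives $\eps_j\gtrsim s_0^{-\alpha_j}(s_0/s)^{M_*K_0+1}$, which exceeds $s^{-m_0/2}$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:many} and~\ref{thm:rates}}

\emph{Step 1: Selection of the data.} Under \eqref{eq:bootstrap}, Lemmas~\ref{lem:structure} and~\ref{lem:E} bound $F$ and $\nabla_{t,x}F$ in $L^2(\Sigma_s\cap\Dm)$ on bounded $s$-intervals. By Lemmas~\ref{lem:weak} and~\ref{lem:bootstrap}, the solution and \eqref{eq:bootstrap} persist for as long as $Z\in\mathbb B$.

The boundary of $\mathbb B$ is crossed transversally outwards. Indeed, $|y'|\lesssim\nu^{7/5}=o(s^{-5/4})$, so $s^{1/4}|y|$ is strictly increasing when it equals $1$. When $|p|=K_2/s$, Lemma~\ref{lem:modulation} gives $|p'-p|\le(\frac12+o(1))|p|$, so $s|p|$ is strictly increasing.

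Suppose that every solution reached $\partial\mathbb B$. The first point reached would depend continuously on $Z_0$, and would equal $Z_0$ for $Z_0\in\partial\mathbb B$. This would be a retraction of $\mathbb B$ onto its boundary, which is impossible. Hence some solution satisfies \eqref{eq:bootstrap} and $Z\in\mathbb B$ for all $s\ge s_0$.

\emph{Step 2: The exterior.} Let $t_*$ be the value of $t$ on the flat part of $\Sigma_{s_0}$. For $|x|\ge4t$ and $t\le t_*$, put $t_1=\min(|x|/3,t_*)$. The ball of radius $3t_1/2$ about $x$ at time $t_1$ lies outside the light cone. It is contained in $\Dm$ or in the initial slice. After rescaling, the data on it are small, so Lemma~\ref{lem:weak} gives a smooth solution near $(t,x)$.

By uniqueness, these local solutions glue to a smooth solution on $(0,e^{-s_0}]\times\R^4$. It has finite energy because the data do.

\emph{Step 3: The profile.} Put $\lambda_j=t\eps_j/\gamma_j$, with $\eps_j$ evaluated at $s=-\log(t/\gamma_j)$. Let $x_j(t)$ be the point at time $t$ on the line corresponding to $y_j(s)$. Since $y_j\to y_j^*$, we have $x_j=v_jt+o(t)$.

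By Lemmas~\ref{lem:structure} and~\ref{lem:E}, on $\Sigma_s\cap\Dm$ the tensor $Q[F]$ is within $o(1)$ in $L^1$ of the sum of the localised instanton tensors. By \eqref{eq:system}, the $s$-derivative of this scale invariant density is $O(\En+\Nn)=o(1)$ in $L^1$. Inside the cone, the flat slice at time $t$ is a graph over $\Sigma_{|\log t|}$ along the $s$-lines, with bounded height. So the same approximation holds on the flat slice.

At scale $\lambda_j$, the $s$-lines converge to parallel lines with velocity $v_j$, and $z/\eps_j$ converges to the spatial coordinates of the corresponding rest frame. This proves \eqref{eq:collision}. The bounds on the scales follow from Lemma~\ref{lem:bootstrap}, and Theorem~\ref{thm:many} is proved.

\emph{Step 4: The rates.} In the symmetric case, Lemma~\ref{lem:M} turns \eqref{eq:discrete} into
\begin{align*}
\ell_1(s+1)-\ell_1(s)&=-\tfrac34\big(\tilde\eps_1^2+2\alpha\tilde\eps_2^2\big)+O(\kappa'/s),\\
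\ell_2(s+1)-\ell_2(s)&=-\tfrac34\big(2\alpha\tilde\eps_1^2+\tilde\eps_2^2\big)+O(\kappa'/s).
\end{align*}
By Proposition~\ref{prop:main}, the errors are in fact $o(1/s)$ as $s\to\infty$. The increment of $\ell_2-\ell_1$ is
\[
-\tfrac34(2\alpha-1)(\tilde\eps_1^2-\tilde\eps_2^2)+O(\kappa'/s).
\]
Since $sX\ge c$ and $\kappa'$ is small, this is at most $-c'/s$ whenever $\tilde\eps_2\le\tilde\eps_1/2$. That condition holds initially, so $\eps_2/\eps_1\to0$.

The increment of $\log(s\tilde\eps_1^2)$ is then $(1-\frac32s\tilde\eps_1^2+o(1))/s$. Hence $s\eps_1^2\to2/3$. The increment of $\ell_2$ is therefore $-(\alpha+o(1))/s$, so $\eps_2=s^{-\alpha+o(1)}$. This proves Theorem~\ref{thm:rates}. \qed

\appendix
\section{Instanton computations}\label{app}

\paragraph{Curvature.}
We have $d\theta=-\theta\wedge\theta$. Put $\varpi^\pm=2\,d\log r\wedge\theta\pm\theta\wedge\theta$, so that
\[
\omega=r^2\varpi^-,\qquad d(r^{-2}\theta)=-r^{-2}\varpi^+ .
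\]
The forms $\varpi^\pm$ have opposite duality. In the cylindrical metric, $|\theta|^2=3$ and $|\varpi^\pm|^2=24$. Write $f=f_\eps$ and let a dot denote $r\partial_r$, so that $\dot f=2f(1-f)$. Since $I=(1-f)\theta$,
\[
B_I=-f(1-f)\varpi^+,\qquad \iota_{Y_0^0}B_I=-2f(1-f)\theta .
\]
For an orthonormal basis $e_a$ of $\g$ we have $\sum_a|[e_a,u]|^2=8|u|^2$. Hence, for every Euclidean unit vector $n$,
\begin{equation}\label{eq:bracket}
\big|[\iota_nB_I,u]\big|=\frac{4\sqrt2\,\eps^2}{(\eps^2+r^2)^2}|u| .
\end{equation}

\paragraph{Harmonic sections.}
For constant $m$, the Euclidean operators satisfy
\begin{equation}\label{eq:harmonic}
\Delta_I(fm)=0,\qquad D_I^*(f\omega)=6\,\iota_{Y_0^0}B_I .
\end{equation}
The first identity is $\ddot f+2\dot f=8(1-f)^2f$. For the second, a radial function $k$ satisfies
\[
(D_I(k\theta))^-=\Big(\frac{\dot k}4+\frac{(2f-1)k}2\Big)\varpi^- .
\]
By symmetry, $D_I^*(f\omega)$ is a radial multiple of $\theta$. Taking adjoints gives
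\[
D_I^*(f\omega)=-2\big(\dot f+4(1-f)f\big)\theta=-12f(1-f)\theta .
\]

\paragraph{Proof of Lemma~\ref{lem:M}.}
Since $|\omega|^2=24$ at the centre of the chart, $M_{jj}=3/4$. In the chart centred at $y_k^*$, the point $y_j^*$ satisfies
\[
w=\frac{\gamma_{jk}+1}2,\qquad r^2w=2(\gamma_{jk}-1).
\]
There the two terms of \eqref{eq:tail} have $h$-lengths $\sqrt{24}/(r^4w^2)$ and $\sqrt{24}/(16w^2)$. Hence $|M_{jk}|\le3/(\gamma_{jk}-1)^2$ for either choice of signs. In case (b), \eqref{eq:positive} follows by diagonal dominance.

In case (a), let $\omega_k$ be the form $\omega$ of the chart centred at $y_k^*$, and put $b=\sum_kc_kO_k\omega_k$. This form is closed and anti-self-dual, so its components are harmonic in every chart. The $L^2$ pairing of $2$-forms is conformally invariant. By the mean value property,
\[
(b,O_j\omega_j)_{L^2(\Hy)}=\mathcal V\,\ip{b(y_j^*)}{O_j\omega_j},
\]
where $\mathcal V$ is the Euclidean volume of $\{|z|<2\}$. Therefore
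\[
\sum_{j,k}M_{jk}(O)c_jc_k=\frac{\norm b^2_{L^2(\Hy)}}{32\,\mathcal V}.
\]
Take a chart centred at none of the $y_k^*$. Each $\omega_k$ is the pullback of a constant form by a M\"obius map. It is rational, and its only pole is the reflection of $y_k^*$ in the boundary sphere. These poles are distinct, so $b\ne0$ unless all $c_k$ vanish. Compactness gives \eqref{eq:positive}.

Finally, on the real axis one computes $d(r^{-2}\theta)=r^{-4}\,d\bar z\wedge dz$. In the setting of Theorem~\ref{thm:rates}, let $z_1,z_2$ be the two charts. At $y_2^*$ we have $dz_2=w\,d\bar z_1$. The relevant part of $\Phi_1$ at that point is thus
\[
\frac{\omega_2}{r^4w^2}=\frac{\omega_2}{4(\gamma_2-1)^2}.
\]
For $O_1=O_2$ this gives $M_{21}=3/(\gamma_2-1)^2$. The computation of $M_{12}$ is the same. \qed

\end{document}
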